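% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\def\br{\Bbb R}
\def\bc{\Bbb C}
\def\bz{\Bbb Z}
\def\bF{\Bbb F}
\def\bG{\Bbb G}
\def\bE{\Bbb E}
\def\bM{\bold M}
\def\ce{\Cal E}
\def\ch{\Cal H}
\def\cl{\Cal L}
\def\cp{\Cal P}
\def\Lim{\operatorname{Lim}}

\topmatter
\title Nearly Orthonormal Fourier Bases on Fractals in General Position \endtitle
\rightheadtext{Fourier Bases on Fractals in General Position}
\abstract Fourier bases and frames for self-similar measures have been obtained from arithmetic relations between digits and scale, and the ternary Cantor measure is now known to have no Fourier frame. We show that fractals in {\it general position\/} need no arithmetic. Take a separated affine system on the line with one contraction ratio, or a separated non-lattice conformal system of non-integer dimension on the line or in the plane. After almost every analytic change of coordinates, Hausdorff measure on the attractor has {\it Riesz bases\/} of exponentials with integer frequencies and with both bounds arbitrarily close to~$1$. It also has an exact weighted Plancherel formula. The same holds simultaneously for all subsets of positive measure and all bounded densities. The proof rests on an inequality of G\aa{}rding type for trace class operators. As an application, we obtain such bases for a generic real-analytic iterated function system.
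\endabstract
\endtopmatter

\document
\head 1. Introduction \endhead
Let $\nu$ be a Borel probability measure on $\br^d$, and give $\cl^2(\nu)$ the inner product $\langle f,g\rangle:=\int\bar fg\,d\nu$. We write $e(t):=e^{i2\pi t}$ and $e_\lambda(x):=e(\lambda\cdot x)$. A family $\{e_\lambda:\lambda\in\Lambda\}$ is a {\it frame\/} if $\sum_\Lambda|\langle e_\lambda,f\rangle|^2$ is comparable to $\|f\|^2$ for $f\in\cl^2(\nu)$. For $0<\epsilon<1$, we call it {\it $\epsilon$-orthonormal\/} if all finite sums satisfy
$$
(1-\epsilon)\sum|\xi_\lambda|^2\leq\Bigl\|\sum\xi_\lambda e_\lambda\Bigr\|^2\leq(1+\epsilon)\sum|\xi_\lambda|^2. \tag 1.1
$$
If it is also total, it is an {\it $\epsilon$-orthonormal basis}. This is a Riesz basis, or exact frame, with constants $1\pm\epsilon$.

Jorgensen and Pedersen \cite{JoPe1} sought frame estimates for fractal measures by iterating those for regions in $\br^d$. The constants multiply at each step, and what survives in the limit is an asymptotic estimate like that of Strichartz \cite{Str1}. Orthonormal bases were later found when the digits come from a Hadamard matrix, see \cite{JoPe2} and \cite{DHL}. Frames or Riesz bases are known for certain non-spectral convolutions \cite{HLL, LaWa}, and frames for Bernoulli convolutions with ratios such as $2/5$ \cite{WaTa}. On the other hand, de Dios Pont, Liehr and Taylor \cite{DLT} answered a question from \cite{Str2} by showing that the ternary Cantor measure has no frame; see also \cite{FSW}. Nor does Fourier decay produce frames, since many Salem measures have none \cite{LiLi}.

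The positive results just listed depend on a convolution structure, which a nonlinear perturbation destroys. They leave open whether a {\it typical\/} iterated function system has a Fourier basis, or even a frame. We shall prove that it has bases which are as close to orthonormal as one wishes.

Let $\bF$ be $\br$ or $\bc$, identified with $\br^d$ $(d=1,2)$, so that $\lambda\cdot x=\operatorname{Re}\bar\lambda x$. Let $D\subset\bF$ be a compact interval, respectively a closed disc. A {\it conformal system\/} is a finite family of at least two injective maps $\sigma_b:D\to D$, $b\in B$, with $0<|\sigma_b'|<1$. The maps are $C^{1+\alpha}$ if $d=1$, and holomorphic near $D$ if $d=2$. We always assume that the pieces of the attractor $K=\bigcup_b\sigma_b(K)$ are disjoint. Its dimension $s$ then lies in $(0,d)$, and the normalized Hausdorff measure $\mu$ on $K$ satisfies
$$
\mu=\sum_{b\in B}(|\sigma_b'|^s\mu)\circ\sigma_b^{-1},\qquad
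\mu\{y:|x-y|\leq r\}\asymp r^s\quad(x\in K,\ r\leq1). \tag 1.2
$$
For a word $w$, let $\sigma_w$ be the corresponding composition. By bounded distortion, the {\it cylinders\/} $\sigma_w(K)$ are, after rescaling, uniformly bi-Lipschitz copies of $K$. The distance from a cylinder to the rest of $K$ is at least a constant times its diameter. For these standard facts, see \cite{MaUr}. The derivative of $\sigma_w$ at its fixed point is called a {\it multiplier}. We consider two kinds of systems:
\roster
\item"{(A)}" {\it Affine systems:\/} $\sigma_b(x)=q(x+b)$, where $B\subset\bF$, and $s<1$.
\item"{(N)}" {\it Non-lattice systems:\/} the multipliers generate a dense subgroup of $\bG:=\bF^*/\{\pm1\}$, and $s\neq1$.
\endroster
On the line the restrictions on $s$ are automatic. There (A) consists of the separated systems of the form studied in \cite{JoPe1}, with arbitrary real ratio and digits. Condition (N) holds as soon as the moduli of two multipliers have incommensurable logarithms.

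Fix numbers $c_j>0$ with $c_j^{1/j}\to0$, and let $\zeta_j$ be independent standard Gaussian vectors in $\bF$. Our change of coordinates is the random entire function
$$
\varphi(x):=x+\sum_{j=0}^\infty c_j\zeta_jx^j. \tag 1.3
$$
Let $\ce$ be the event that $\varphi$ is injective on $K$ and $\varphi'\neq0$ on $K$. Its probability tends to $1$ when the sequence $(c_j)$ is multiplied by a factor tending to $0$. For $\varphi$ near the identity, $\varphi(K)$ is the attractor of the conjugate system $\varphi\circ\sigma_b\circ\varphi^{-1}$.

\proclaim{Theorem 1.1} Let a system of type \rom{(A)} or \rom{(N)} be given, and let $\Gamma\subset\bz^d$ have positive upper density. Almost surely on $\ce$, the following holds for every probability measure $\nu$ which has a bounded density with respect to $s$-dimensional Hausdorff measure on $\varphi(K)$.
\roster
\item"{(a)}" For every $\epsilon\in(0,1)$ there is a set $\Lambda\subset\Gamma$ such that $\{e_\lambda:\lambda\in\Lambda\}$ is an $\epsilon$-orthonormal basis for $\cl^2(\nu)$.
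\item"{(b)}" There are weights $w_\lambda\geq0$ such that $\sum_{\lambda\in\Gamma}w_\lambda|\langle e_\lambda,f\rangle|^2=\|f\|^2$ for all $f\in\cl^2(\nu)$.
\endroster\endproclaim

In particular, almost every analytic copy of the ternary Cantor measure has Riesz bases of exponentials, so the obstruction in \cite{DLT} is unstable. In Section 4.3 we deduce that (a) and (b) hold for a residual set of real-analytic systems on the line. To our knowledge, even the existence of frames is new in both situations.

The density in the theorem need not be bounded below, and it may be the indicator function of any set of positive measure, suitably normalized. Both statements fail for Lebesgue measure, by results of Lai \cite{Lai} and of Kozma, Nitzan and Olevskii \cite{KNO}, respectively.

The proof does not use a dual system. Regard $\lambda\mapsto\langle e_\lambda,Te_\lambda\rangle$ as the {\it symbol\/} of a self-adjoint trace class operator $T$. In Section 2 we derive (a) and (b) from the property that every such operator with a nonnegative symbol is positive. To establish this property, we note that a change of $\varphi$ of size $1/|\lambda|$ hardly alters its distribution, but rotates the phases of $e_\lambda$ on different cylinders independently. If the Fourier transform is shared among many cylinders, a small bias in these phases suffices to imitate any prescribed function. Section 3 shows that it is so shared, and Section 4 carries out the argument.

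Several tools come from earlier work. Random images are a classical source of Fourier decay, see \cite{Kah} and \cite{Eks}. The solution of the Kadison--Singer problem \cite{MSS} was applied to Riesz sequences on fractals in \cite{DEL}, and we use it in the same form. We also use the additive energy bounds of Dyatlov and Zahl \cite{DyZa} and of Cladek and Tao \cite{ClTa}. Lemma 3.3.1 is a variant of the renewal theorem in \cite{Lal}.

\head 2. From Positivity to Bases \endhead
\subhead 2.1 Ample families \endsubhead
Let $\ch$ be a separable Hilbert space, and put $P_fh:=\langle f,h\rangle f$. We call a countable family $\{e_\lambda:\lambda\in\Gamma\}$ in $\ch$ {\it ample\/} if every $P_f$, $f\in\ch$, is a limit in operator norm of finite sums
$$
\sum_\lambda w_\lambda P_{e_\lambda},\qquad w_\lambda\geq0. \tag 2.1
$$
By the Hahn--Banach theorem, this is the positivity property described above. It suffices to check it for a dense set of $f$. If $J:\ch\to\ch'$ is bounded and has dense range, then $J$ maps ample families to ample families, because $JP_fJ^*=P_{Jf}$.

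We shall need the following result of Bownik, Casazza, Marcus and Speegle \cite{BCMS; Theorem 6.12}. {\it For each $\epsilon\in(0,1)$ there is a constant $C_\epsilon$ such that every family of unit vectors $u_i$ with $\|\sum P_{u_i}\|\leq N$ can be partitioned into at most $C_\epsilon N$ subfamilies which are $\epsilon$-orthonormal.}

\proclaim{Lemma 2.1.1} Let $\{e_\lambda\}$ be an ample family of unit vectors. Let $V\subset\ch$ be a finite-dimensional subspace with orthogonal projection $P_V$, let $f\perp V$ be a unit vector, and let $\eta>0$. Then there is a finite $\epsilon$-orthonormal subfamily, indexed by $\Lambda$, such that
$$
\sum_{\lambda\in\Lambda}|\langle e_\lambda,f\rangle|^2\geq\frac1{8C_\epsilon}
\qquad\text{and}\qquad\sum_{\lambda\in\Lambda}\|P_Ve_\lambda\|^2\leq2\eta. \tag 2.2
$$\endproclaim

\demo{Proof} Choose $\gamma\in(0,1/2)$ with $\gamma\dim V\leq\eta/4$. Take a sum \rom{(2.1)} within $\gamma$ of $P_f$, with rational weights $w_\lambda=n_\lambda/N$. Repeat each $e_\lambda$ exactly $n_\lambda$ times. The resulting family satisfies the hypothesis of the quoted result with $2N$, so it splits into at most $2C_\epsilon N$ parts which are $\epsilon$-orthonormal. No part contains a repeated vector.

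Let $a_j$ and $b_j$ be the two sums in \rom{(2.2)} for the $j$th part. Then $a_j\leq2$, $\sum a_j\geq N/2$, and $\sum b_j\leq N\gamma\dim V\leq N\eta/4$. Hence $a_j-b_j/\eta\geq1/(8C_\epsilon)$ for some $j$, and this part satisfies \rom{(2.2)}.\qed\enddemo

\subhead 2.2 Iteration \endsubhead
The lower bound in \rom{(2.2)} does not depend on $V$ or $\eta$. We can therefore iterate with errors that add, rather than multiply.

\proclaim{Theorem 2.2.1} An ample family of unit vectors contains an $\epsilon$-orthonormal basis for every $\epsilon\in(0,1)$. Moreover, there are weights $w_\lambda\geq0$ with $\sum w_\lambda P_{e_\lambda}=I$ in the weak operator topology.\endproclaim

\demo{Proof} Let $g_1,g_2,\ldots$ list a countable dense subset of $\ch$, with each element occurring infinitely often, and let $\epsilon<1/2$. Suppose that finite sets $\Lambda_1,\ldots,\Lambda_{k-1}$ have been chosen, and let $V_k$ be the span of the corresponding vectors. If $g_k\in V_k$, put $\Lambda_k:=\emptyset$. Otherwise obtain $\Lambda_k$ from Lemma 2.1.1, with $V=V_k$ and with $f$ the normalization of $g_k-P_{V_k}g_k$. Take $\eta$ so small that the matrix of inner products between the new and the old vectors has norm at most $2^{-k}\epsilon$.

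The Gram matrix of all the chosen vectors is then within $2\epsilon$ of the identity. The projection of $f$ on the span of the new vectors has squared norm at least $1/(16C_\epsilon)$, so
$$
\operatorname{dist}(g_k,V_{k+1})^2\leq\Bigl(1-\frac1{16C_\epsilon}\Bigr)\operatorname{dist}(g_k,V_k)^2.
$$
Each $g_k$ recurs infinitely often, and so lies in the closed span. Thus we have a $2\epsilon$-orthonormal basis.

For the second assertion, put $A_1:=I$. Given a positive invertible $A_k$, let $Q_k$ be the orthogonal projection on $\bc A_k^{1/2}g_k$. Choose a sum $S_k$ of the form \rom{(2.1)} within $\frac14\|A_k^{-1}\|^{-1}$ of $\frac12A_k^{1/2}Q_kA_k^{1/2}$, and put $A_{k+1}:=A_k-S_k$. Then
$$
\tfrac14A_k\leq A_{k+1}\leq A_k\qquad\text{and}\qquad
\langle g_k,A_{k+1}g_k\rangle\leq\tfrac34\langle g_k,A_kg_k\rangle.
$$
Hence $A_k\to0$ weakly, that is, $\sum S_k=I$.\qed\enddemo

\head 3. Estimates at a Single Scale \endhead
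\subhead 3.1 Notation and the upper estimate \endsubhead
From now on $\ch:=\cl^2(\mu)$, and $E_\lambda:=e_\lambda\circ\varphi\in\ch$. The event $\ce$ is the union over $A=1,2,\ldots$ of the events
$$
\Omega:=\bigl\{|\varphi(x)-\varphi(y)|\geq|x-y|/A\text{ on }K,\quad|\varphi'|,|\varphi''|\leq A\text{ on }D\bigr\}.
$$
We fix $A$. Since $K$ is perfect, $|\varphi'|\geq1/A$ on $K$ when $\Omega$ occurs.

Let $\Gamma_R:=\{\lambda\in\Gamma:R\leq|\lambda|<2R\}$. The scale $R$ will tend to infinity along a sequence for which $|\Gamma_R|\gtrsim R^d$. For a function $F$ of $\varphi$ and $\lambda$, define the mean
$$
\bM F:=\bE\Bigl[1_\Omega\frac1{|\Gamma_R|}\sum_{\lambda\in\Gamma_R}F\Bigr].
$$
There are two more parameters, a number $L\geq1$ and a level $n$. The letter $Q$ runs over the cylinders of level $n$, and $\delta$ is their largest diameter. We take $R$ large in terms of $L$ and $n$, and write
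$$
\Lim:=\limsup_{L\to\infty}\ \limsup_{n\to\infty}\ \limsup_{R\to\infty}.
$$
Constants may depend on the system, $(c_j)$, $\Gamma$, $A$, and fixed test functions. They do not depend on $L$, $n$ or $R$ unless this is indicated.

We define a length $\rho$ and a map $\pi:K\to K$ as follows. In case (N), let $\rho:=1/R$ and let $\pi$ be the identity. In case (A), let $\rho:=|q|^k$, where $k$ is determined by $L\leq R\rho<L/|q|$. Fix $p\in K$, and let $\pi$ collapse each cylinder $\sigma_w(K)$ of level $k$ to the point $\sigma_w(p)$. These cylinders have measure $\rho^s$. In both cases
$$
1\leq R\rho\lesssim L,\qquad|\pi x-x|\lesssim\rho,\qquad\pi(Q)\subset Q.
$$
Suppressing $\lambda$ from the notation, we put
$$
X:=R^{s/2}E_\lambda,\quad X':=\rho^{-s/2}E_\lambda\circ\pi,\quad
X_Q:=\int_QX\,d\mu,\quad X'_Q:=\int_QX'\,d\mu.
$$
Thus $X'=X$ in case (N). The first lemma is a discrete form of the upper estimate in \cite{Str1}.

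\proclaim{Lemma 3.1.1} On $\Omega$ we have, for $h\in\ch$ and every ball $U$ of radius $N\geq1$,
$$
\sum_{\lambda\in U\cap\bz^d}|\langle h,E_\lambda\circ\pi\rangle|^2\lesssim N^d(\rho+1/N)^s\|h\|^2. \tag 3.1
$$
Moreover,
$$
\frac1{|\Gamma_R|}\sum_{\lambda\in\Gamma_R}\bigl(|\langle h,X\rangle|^2+|\langle h,X'\rangle|^2\bigr)\lesssim\|h\|^2. \tag 3.2
$$\endproclaim

\demo{Proof} Majorize $1_U$ by a translate of $\psi(\cdot/N)$, where $\psi\geq0$ is a fixed Schwartz function with compactly supported Fourier transform. By Poisson summation, the resulting quadratic form in $h$ has a kernel which is $O(N^d)$, and which vanishes unless $\varphi(\pi x)-\varphi(\pi y)$ is within $O(1/N)$ of $\bz^d$. For fixed $x$, this confines $y$ to $O(1)$ balls of radius $O(\rho+1/N)$. Now \rom{(1.2)} and Schur's test give \rom{(3.1)}. The proof also applies with $(\pi,\rho)$ replaced by $(\operatorname{id},1/R)$, and $N=2R$ gives \rom{(3.2)}.\qed\enddemo

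We shall often use such bounds in the following way. If vectors $Y$ satisfy \rom{(3.2)} on $\Omega$ with constant $C$, then the spectral theorem gives
$$
\bM|\langle Y,SY\rangle|\leq C\,\bM\|S\|_1 \tag 3.3
$$
for every random self-adjoint trace class operator $S$ which does not depend on $\lambda$.

\subhead 3.2 Fourth moments \endsubhead
The dimension $s$ is not an integer, so \cite{ClTa; Theorem 1.5} applies. {\it If a measure $\tau$ on the unit ball of $\br^d$ is $s$-regular, in the sense of the second relation in \rom{(1.2)}, then
$$
\tau^4\{|x_1-x_2-x_3+x_4|\leq r\}\lesssim r^{s+2\beta}, \tag 3.4
$$
where $\beta>0$ and the implied constant depend only on $d$, $s$ and the regularity constant.} We may assume that $2\beta\leq s$.

The same bound holds for a product of translates of four such measures $\tau_j$. Indeed, the left side is then $\lesssim r^d\int_{|\xi|\lesssim1/r}\prod_j|\hat\tau_j|\,d\xi$. H\"older's inequality reduces this to the quantities $r^d\int_{|\xi|\lesssim1/r}|\hat\tau_j|^4\,d\xi$, and each of these is at most a constant times the left side of \rom{(3.4)} for $\tau_j$.

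For $(x_1,\ldots,x_4)\in K^4$ and $\lambda\in\Gamma_R$, put $y_j:=\pi x_j$ and
$$
\gather
t:=y_1-y_2,\qquad u:=y_1-y_3,\qquad\Delta:=y_1-y_2-y_3+y_4,\\
W:=\bigl|\bE\,e\bigl(\lambda\cdot(\varphi(y_1)-\varphi(y_2)-\varphi(y_3)+\varphi(y_4))\bigr)\bigr|.
\endgather
$$
The expectation here is over the whole probability space.

\proclaim{Lemma 3.2.1} For each fixed $c>0$,
$$
\int_{|u|\leq|t|\leq\delta}W\,d\mu^4\lesssim\rho^{2s}\delta^\beta
\qquad\text{and}\qquad
\int_{cL/R\leq|t|\leq|u|}W\,d\mu^4\lesssim\rho^{2s}L^{-\beta}. \tag 3.5
$$
Furthermore, for bounded non-random $h$,
$$
\bE\sum_Q|X'_Q|^4\lesssim\delta^\beta\qquad\text{and}\qquad\bE|\langle h,X\rangle|^4\lesssim\|h\|_\infty^4. \tag 3.6
$$\endproclaim

\demo{Proof} By \rom{(1.3)},
$$
W=\exp\Bigl(-2\pi^2|\lambda|^2\sum_jc_j^2|y_1^j-y_2^j-y_3^j+y_4^j|^2\Bigr).
$$
The alternating sum is $\Delta$ for $j=1$, and $2tu+O(|\Delta|)$ for $j=2$. Hence $W\leq\exp(-c'R^2(|\Delta|+|tu|)^2)$ for some $c'>0$. To prove \rom{(3.5)}, it is therefore enough to bound the measure of the part of each region where
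$$
|\Delta|+|tu|\leq m/R, \tag 3.7
$$
allowing a factor polynomial in $m=1,2,\ldots$.

We claim that, for $\rho\leq a\lesssim b$,
$$
\mu^4\{|t|\leq a,\ |u|\leq b,\ |\Delta|\leq m\rho\}
\lesssim m^{3s}\rho^{2s}(ab/\rho)^s(\rho/a)^{2\beta}. \tag 3.8
$$
Only $a\lesssim1$ will be needed. Partition $K$ into cylinders of diameter $\asymp a$. On the set in question, $|x_1-x_2|\lesssim a$, $|x_1-x_3|\lesssim b$ and $|x_3-x_4|\lesssim ma$. So there are $O(a^{-s}(b/a)^sm^s)$ relevant quadruples of cylinders. Since $|x_1-x_2-x_3+x_4|\lesssim m\rho$, rescaling and \rom{(3.4)} show that each contributes $O(a^{4s}(m\rho/a)^{s+2\beta})$. This proves \rom{(3.8)}. Interchanging $x_2$ and $x_3$ gives the same bound with $t$ and $u$ interchanged.

Now split the regions according to the least $a\in\{\rho,2\rho,4\rho,\ldots\}$ for which $\min(|t|,|u|)\leq a$. We omit powers of $m$. In the first region, \rom{(3.7)} allows us to take $b=\delta$ if $a=\rho$, and $b=\min(\delta,2m/(Ra))$ otherwise. In both cases $(ab/\rho)^s\lesssim(\delta a/\rho)^\beta$, and summing \rom{(3.8)} over $a$ gives $\rho^{2s}\delta^\beta$.

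In the second region $|t|\gtrsim L/R\gtrsim\rho$. So $a\asymp|t|$, and we may take $b\asymp m/(Ra)$. Summing \rom{(3.8)} over $a\gtrsim L/R$ gives
$$
\rho^{2s}(R\rho)^{2\beta-s}L^{-2\beta}\leq\rho^{2s}L^{-\beta}.
$$

The first bound in \rom{(3.6)} follows by expanding the fourth powers and using the first bound in \rom{(3.5)}, together with the symmetry between $t$ and $u$. The same argument with $(\pi,\rho)=(\operatorname{id},1/R)$ and $\delta=\operatorname{diam}K$ gives the second.\qed\enddemo

\subhead 3.3 Distribution over the cylinders \endsubhead
We next show that the masses $|X'_Q|^2$ are spread over $K$ with a positive density. In case (N), this requires the distribution of nearby pairs of points. For $\psi\in C_c(\bF)$, $x\in K$ and $v\in\bF^*$, let
$$
F_\psi(x,v):=|v|^s\int\psi(v(x-y))\,d\mu(y).
$$
By \rom{(1.2)}, $|F_\psi|\lesssim r^s\|\psi\|_\infty$ if $\psi$ is supported in $\{|t|\leq r\}$.

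\proclaim{Lemma 3.3.1} In case \rom{(N)} there are a constant $c_\mu>0$ and a subsequence of the scales $R$ along which, for every $\psi\in C_c(\bF)$,
$$
F_\psi(\cdot,R)\to c_\mu\int\psi(t)|t|^{s-d}\,dt\qquad\text{weak-$*$ in }\cl^\infty(\mu).
$$\endproclaim

\demo{Proof} A diagonal argument gives a subsequence along which all the weak-$*$ limits $\Pi_\psi\in\cl^\infty(\mu)$ exist. For odd $\psi$ the limit is zero, as one sees by testing against a continuous function and interchanging $x$ and $y$.

Let $\psi$ be even, and put $\psi_v:=|v|^s\psi(v\,\cdot)$. Then $F_\psi(x,Rv)$ converges weak-$*$ on $K\times\bG$ to the bounded function $\Pi(x,v):=\Pi_{\psi_v}(x)$. Here $\bG$ carries Haar measure. Disjointness of the pieces and \rom{(1.2)} give
$$
F_\psi(\sigma_bx,Rv)=F_\psi(x,Rv\sigma_b'(x))+o(1),
$$
and so $\Pi(\sigma_bx,v)=\Pi(x,v\sigma_b'(x))$ almost everywhere. Hence $\iint g\Pi=\iint(\cp g)\Pi$ for $g\in\cl^1(K\times\bG)$, where
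$$
\cp g(x,v):=\sum_b|\sigma_b'(x)|^sg\bigl(\sigma_bx,v/\sigma_b'(x)\bigr).
$$
The Fourier transform in $v$ turns $\cp$ into the transfer operators
$$
\cp_\chi h:=\sum_b|\sigma_b'|^s\,\overline{\chi(\sigma_b')}\;h\circ\sigma_b,
$$
indexed by the characters $\chi\in\hat\bG$. The group $\hat\bG$ is $\br$ or $\br\times\bz$.

We use the complex Ruelle--Perron--Frobenius theorem \cite{PaPo; Chapter 4}. On H\"older functions, the spectrum of $\cp_\chi$ lies in the closed unit disc. It contains $1$ only if $\chi(\sigma_b')=(h\circ\sigma_b)/h$ for all $b$, with some continuous unimodular $h$. Such an identity makes $\chi$ trivial on all multipliers, and so $\chi=1$ by (N). Therefore $\frac12(I+\cp_\chi)$ has spectral radius less than $1$ for $\chi\neq1$.

Take $g(x,v)=g_0(x)g_1(v)$, with $g_0$ H\"older and $\hat g_1\in C_c^\infty(\hat\bG\setminus\{1\})$. By compactness, the functions $\hat g_1(\chi)2^{-j}(I+\cp_\chi)^jg_0$ tend to zero uniformly and exponentially fast as $j\to\infty$. So do their derivatives in the real parameter of $\chi$. Plancherel's theorem and the Cauchy--Schwarz inequality now give $2^{-j}(I+\cp)^jg\to0$ in $\cl^1$. Hence $\iint g\Pi=0$.

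It follows that the bounded function $v\mapsto\int g_0\Pi(\cdot,v)\,d\mu$ has its Fourier transform supported at the trivial character, and so is constant. Thus $\Pi$ does not depend on $v$. It is then invariant under every $\sigma_b$, and it is constant because $\mu$ is equivalent to an ergodic Gibbs measure.

We have shown that $\psi\mapsto\Pi_\psi$ is a positive scalar functional which is invariant under $\psi\mapsto\psi_v$ for all $v\in\bF^*$. It is therefore given by a multiple of $|t|^{s-d}\,dt$. The lower bound in \rom{(1.2)} shows that this multiple is not zero.\qed\enddemo

We pass to this subsequence. The Fourier transform of the distribution $c_\mu|t|^{s-d}$ is $c_\mu'|\xi|^{-s}$, with $c_\mu'>0$. In case (N), put
$$
\kappa:=c_\mu'|\lambda/R|^{-s}\qquad\text{and}\qquad\theta:=|\varphi'|^{-s}.
$$
In case (A), put $\kappa:=\theta:=1$. In both cases $\kappa\asymp1$ is non-random, and $\theta\asymp1$ on $K$ does not depend on $\lambda$. If $g$ is locally constant on $K$ and $n$ is large, we write $g(Q)$ for its value on $Q$.

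\proclaim{Proposition 3.3.2} For every locally constant $g$,
$$
\Lim\ \bM\Bigl|\sum_Qg(Q)|X'_Q|^2-\kappa\int g\theta\,d\mu\Bigr|=0.
$$\endproclaim

\demo{Proof} The sum equals
$$
\rho^{-s}\sum_Q\iint_{Q\times Q}g(x)\,e\bigl(\lambda\cdot(\varphi(\pi x)-\varphi(\pi y))\bigr)\,d\mu(x)\,d\mu(y).
$$
We split it into a near part and a far part. In case (A), the near part is the integral over $\pi x=\pi y$. In case (N), it is obtained by inserting $\psi_0(R(x-y)/L)$, where $0\leq\psi_0\leq1$ is smooth, compactly supported, and equal to $1$ on the unit ball. The far part has a bounded non-random amplitude supported where $L/R\lesssim|\pi x-\pi y|\leq\delta$. By \rom{(3.5)}, its mean square is $O(\delta^\beta+L^{-\beta})$.

In case (A), the near part is exactly $\int g\,d\mu$. In case (N), the cutoff forces $x$ and $y$ into the same $Q$ when $R$ is large. By Taylor's formula, the near part is then
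$$
\int g(x)F_{\psi^{\xi(x)}}(x,R)\,d\mu(x)+o(1),
$$
where $\psi^\xi(t):=\psi_0(t/L)e(\xi\cdot t)$ and $\xi(x):=\lambda\overline{\varphi'(x)}/R$. The function $\psi^{\xi(x)}$ depends continuously, in the supremum norm, on $(x,\lambda/R)$, which ranges over a compact set. So Lemma 3.3.1 allows us to replace $F_{\psi^{\xi(x)}}(x,R)$ by
$$
c_\mu\int\psi_0(t/L)e(\xi(x)\cdot t)|t|^{s-d}\,dt.
$$
For each $\varphi$, the error tends to zero uniformly in $\lambda$ as $R\to\infty$. By bounded convergence its mean tends to zero too. As $L\to\infty$, the last expression tends to $c_\mu'|\xi(x)|^{-s}=\kappa\theta(x)$. This convergence is uniform, since $1/A\leq|\xi(x)|\leq2A$.\qed\enddemo

\subhead 3.4 Removing the discretization \endsubhead
In case (A) we must still pass from $X'$ to $X$. The two differ essentially by a factor $\hat\mu$, and this factor may have zeros.

\proclaim{Lemma 3.4.1} There are numbers $a_Q$, depending measurably on $\varphi$ and $\lambda$, and a constant $\eta=\eta(L)>0$, such that, for large $R$,
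$$
\bM\sum_Q|X_Q-a_QX'_Q|^2\leq C_L\delta^2
\qquad\text{and}\qquad
\bM\sum_{Q:\,|a_Q|<\eta}|X'_Q|^2\leq\frac1L. \tag 3.9
$$\endproclaim

\demo{Proof} In case (N), take $a_Q=\eta=1$. In case (A), for $x$ in the cylinder $\sigma_w(K)$ of level $k$, let
$$
a(v,x):=(R\rho)^{s/2}\int e\bigl(Rv\cdot(\varphi(\sigma_wy)-\varphi(\sigma_wp))\bigr)\,d\mu(y).
$$
Self-similarity gives $X_Q=\int_Qa(\lambda/R,x)X'(x)\,d\mu(x)$. Fix points $x_Q\in Q$, and put
$$
\Phi(\xi):=\int e(\xi\cdot(y-p))\,d\mu(y),\qquad
a_Q(v):=(R\rho)^{s/2}\,\Phi\bigl(Rv\,\overline{q^k\varphi'(x_Q)}\bigr).
$$
We take $a_Q:=a_Q(\lambda/R)$. If $\sigma_w(K)\subset Q$, then
$$
R(\varphi(\sigma_wy)-\varphi(\sigma_wp))=Rq^k\varphi'(x_Q)(y-p)+O(L\delta).
$$
Hence, for $x\in Q$ and $|v|\leq3$, the difference $r(v,x):=a(v,x)-a_Q(v)$ and its $v$-derivatives of order at most $2$ are $O_L(\delta)$. Sobolev's inequality in $v$ gives
$$
|X_Q-a_QX'_Q|^2\lesssim\sum_{|\gamma|\leq2}\int_{|v|\leq3}\Bigl|\int_Q\partial_v^\gamma r(v,x)X'(x)\,d\mu(x)\Bigr|^2dv.
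$$
By \rom{(3.2)}, the mean of the right side is $O_L(\delta^2\mu(Q))$. This proves the first bound.

The argument of $\Phi$ in $a_Q$ stays in a closed ball of radius $O(L)$. The function $\Phi$ is real-analytic and $\Phi(0)=1$, so its zero set has Hausdorff dimension at most $d-1<d-s$. We can thus cover its zeros in that ball by finitely many open balls, of radii $r_j\leq1$, with $\sum r_j^{d-s}$ as small as we please. Let $\eta>0$ be a lower bound for $|\Phi|$ on the rest of the closed ball.

If $|a_Q|<\eta$, then $\lambda$ lies in one of finitely many balls of radii $Ar_j/\rho$, whose centers depend only on $Q$, $\varphi$ and $k$. By \rom{(3.1)}, the sum of $|X'_Q|^2$ over the lattice points in the $j$th ball is
$$
\lesssim r_j^{d-s}\rho^{-d}\mu(Q)\leq r_j^{d-s}R^d\mu(Q).
$$
So the second mean in \rom{(3.9)} is $O(\sum r_j^{d-s})$, and we choose the cover to make it at most $1/L$.\qed\enddemo

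\head 4. The Spectrum of the Perturbed Fractal \endhead
\subhead 4.1 A G\aa{}rding inequality \endsubhead
Throughout this subsection, $T$ is a measurable function from $\Omega$ to the self-adjoint trace class operators on $\ch$, such that almost surely
$$
\|T\|_1\leq1\qquad\text{and}\qquad\langle E_\lambda,TE_\lambda\rangle\geq0\quad\text{for all }\lambda\in\Gamma. \tag 4.1
$$
Call a measurable operator function on $\Omega$ {\it elementary\/} if it takes finitely many values, each a real linear combination of operators $P_h$ with $h$ locally constant. There are elementary $S$ for which $\bM\|T-S\|_1$ is arbitrarily small. We write $r^-:=\max(-r,0)$.

\proclaim{Lemma 4.1.1} Fix $n$ and $\epsilon>0$. For each $R$, let $z$ be a function on $K$ which is constant on every $Q$, satisfies $|z|\leq\epsilon$, and depends in any measurable way on $\varphi$ and $\lambda$. Then
$$
\liminf_{R\to\infty}\bM\langle zX,TzX\rangle\geq-C\epsilon^2,
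$$
where $C$ does not depend on $n$, $\epsilon$ or $z$.\endproclaim

\demo{Proof} We first show that, for every fixed locally constant unimodular $u$,
$$
\bM\langle uX,TuX\rangle^-\to0\qquad\text{as }R\to\infty. \tag 4.2
$$
The set $K$ is totally disconnected. By the theorem of Weierstrass or of Runge, $u$ is therefore a uniform limit on $K$ of functions $e(\operatorname{Re}P)$, where $P$ is a polynomial over $\bF$. By \rom{(3.2)} and the Cauchy--Schwarz inequality, replacing $u$ by another unimodular function $u_1$ changes the mean in \rom{(4.2)} by $O(\|u-u_1\|_\infty)$. So it suffices to prove \rom{(4.2)} for $u=e(\operatorname{Re}P)$.

The substitution $\varphi\mapsto\varphi+\lambda P/|\lambda|^2$ changes $X$ into $uX$. It is a translation $\tau_\lambda$ of a fixed finite set of the variables $\zeta_j$, by amounts $O(1/R)$. Let $S=\sum_i1_{\Omega_i}S_i$ be elementary, where the $\Omega_i$ partition $\Omega$, and put $Z_i:=\langle X,S_iX\rangle^-$. A change of variables gives
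$$
\bE[1_{\Omega_i}Z_i\circ\tau_\lambda]-\bE[1_{\Omega_i}Z_i]
=\bE\bigl[(J_\lambda\cdot1_{\Omega_i}\circ\tau_\lambda^{-1}-1_{\Omega_i})Z_i\bigr],
$$
where $J_\lambda$ is the density of the translated Gaussian measure with respect to the original one. The factor in parentheses tends to zero in mean square, uniformly for $\lambda\in\Gamma_R$, by continuity of translations. Also $\bE Z_i^2$ is bounded, by \rom{(3.6)}. Hence
$$
\bM\langle uX,SuX\rangle^-=\bM\langle X,SX\rangle^-+o(1).
$$
By \rom{(3.3)}, we may replace $S$ by $T$ on both sides at a cost $O(\bM\|T-S\|_1)$. Since $\langle X,TX\rangle^-=0$, this proves \rom{(4.2)}.

Let $Z$ be the supremum of $\langle uX,TuX\rangle^-$ over all unimodular $u$ which are constant on every $Q$. These $u$ form a torus of fixed dimension. On this torus, $\langle uX,TuX\rangle$ is a quadratic form with coefficients $\langle1_QX,T1_{Q'}X\rangle$, whose absolute values have bounded means by \rom{(3.2)}. Applying \rom{(4.2)} on finer and finer finite nets, we get $\bM Z\to0$.

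Now fix $\varphi$ and $\lambda$. Choose the values $u(Q)$ independently at random on the unit circle, with expectations $z(Q)/\epsilon$. Averaging the inequality $\langle uX,TuX\rangle\geq-Z$ over this choice gives
$$
\epsilon^{-2}\langle zX,TzX\rangle+\sum_Q\bigl(1-\epsilon^{-2}|z(Q)|^2\bigr)\langle1_QX,T1_QX\rangle\geq-Z.
$$
Write $T=\sum t_jP_{h_j}$ with the $h_j$ orthonormal. By \rom{(3.2)}, the absolute value of the sum over $Q$ has average over $\Gamma_R$ at most
$$
C\sum_j|t_j|\sum_Q\|1_Qh_j\|^2\leq C.
$$
The lemma follows.\qed\enddemo

\proclaim{Theorem 4.1.2} If $T$ satisfies \rom{(4.1)}, then $\bE[1_\Omega\langle f\theta,Tf\theta\rangle]\geq0$ for every locally constant $f$.\endproclaim

\demo{Proof} Let $a_Q$ and $\eta$ be as in Lemma 3.4.1, and let $C_1$ be a constant with $\kappa\int\theta\,d\mu\leq C_1-1$ on $\Omega$. Call $Q$ {\it good\/} if
$$
|a_Q|\geq\eta,\qquad|X'_Q|\leq\eta/L,\qquad\text{and}\qquad\sum_{Q'}|X'_{Q'}|^2\leq C_1. \tag 4.3
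$$
On good cylinders put $z'(Q):=f(Q)\overline{X'_Q}$ and $z(Q):=z'(Q)/a_Q$. On the others put $z'=z=0$. Define
$$
Y:=zX\qquad\text{and}\qquad Y':=z'X'.
$$
Since $|z|\lesssim1/L$, Lemma 4.1.1 gives
$$
\liminf_{R\to\infty}\bM\langle Y,TY\rangle\geq-CL^{-2}. \tag 4.4
$$

We have $\sum|z'(Q)|^2\lesssim1$ and $\sum|z(Q)|^2\lesssim\eta^{-2}$. Also
$$
|\langle h,Y'\rangle|^2\leq\sum_Q|z'(Q)|^2\sum_Q|\langle1_Qh,X'\rangle|^2,
$$
and similarly for $Y$. Hence $Y'$ satisfies \rom{(3.2)} and \rom{(3.3)} with a constant independent of $L$, $n$ and $R$. The vectors $Y$ satisfy them with a constant which depends on $L$, but not on $n$ or $R$.

Let $h$ be locally constant. For large $n$,
$$
\langle h,Y\rangle-\langle h,Y'\rangle=\sum_Q\overline{h(Q)}\,z(Q)(X_Q-a_QX'_Q),
$$
and this has mean square $O_L(\delta^2)$ by \rom{(3.9)}. So for fixed $L$ and elementary $S$,
$$
\lim_{n\to\infty}\limsup_{R\to\infty}\bM\bigl|\langle Y,SY\rangle-\langle Y',SY'\rangle\bigr|=0. \tag 4.5
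$$
By \rom{(3.3)}, with $L$ still fixed, this extends to $S=T$.

Next,
$$
\langle h,Y'\rangle=\sum_{Q\text{ good}}\overline{h(Q)}f(Q)|X'_Q|^2,
$$
which is uniformly bounded. The last condition in \rom{(4.3)} fails only on a set of pairs $(\varphi,\lambda)$ whose $\bM$-measure has $\Lim$ zero, by Proposition 3.3.2 with $g=1$. By \rom{(3.9)} and \rom{(3.6)}, the sum of $|X'_Q|^2$ over the cylinders which violate one of the first two conditions has mean at most
$$
1/L+C(L/\eta)^2\delta^\beta.
$$
This also has $\Lim$ zero. Proposition 3.3.2 with $g=\bar hf$ therefore gives
$$
\Lim\ \bM|\langle h,Y'\rangle-\kappa\langle h,f\theta\rangle|=0.
$$
Both terms are bounded, so for elementary $S$ we obtain
$$
\Lim\ \bM\bigl|\langle Y',SY'\rangle-\kappa^2\langle f\theta,Sf\theta\rangle\bigr|=0. \tag 4.6
$$
This too extends to $S=T$, because the constant in \rom{(3.3)} for $Y'$ is independent of all three parameters.

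Finally, $\bM[\kappa^2\langle f\theta,Tf\theta\rangle]$ is the product of $\bE[1_\Omega\langle f\theta,Tf\theta\rangle]$ and the average of $\kappa^2$ over $\Gamma_R$. That average is bounded below by a positive constant. So a negative value of the expectation would contradict \rom{(4.4)--(4.6)}.\qed\enddemo

\subhead 4.2 Proof of the main theorem \endsubhead
It remains to apply duality. We do this in a space of random operators, so that the separating operator is automatically measurable.

\demo{Proof of Theorem 1.1} Let $\Cal K$ be the real Banach space of compact self-adjoint operators on $\ch$. Its dual $\Cal S$, the self-adjoint trace class, is separable. Hence the dual of the Bochner space $\cl^1(\Omega;\Cal K)$ is $\cl^\infty(\Omega;\Cal S)$. Consider the convex cone in $\cl^1(\Omega;\Cal K)$ formed by the finite sums $\sum_{\lambda\in\Gamma}w_\lambda P_{E_\lambda}$, where the $w_\lambda$ are bounded nonnegative random variables.

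Let $f$ be locally constant, and suppose that $P_{f\theta}$ is not in the closure of this cone. Then there is a $T\in\cl^\infty(\Omega;\Cal S)$ of norm $1$ which is nonnegative on the cone and has $\bE[1_\Omega\langle f\theta,Tf\theta\rangle]<0$. Since the $w_\lambda$ are arbitrary, $T$ satisfies \rom{(4.1)}. This contradicts Theorem 4.1.2.

So $P_{f\theta}$ is a limit in $\cl^1(\Omega;\Cal K)$ of elements of the cone, and a subsequence converges almost surely. Apply this to a countable dense set of locally constant $f$. The functions $f\theta$ are dense in $\ch$, so $\{E_\lambda:\lambda\in\Gamma\}$ is ample almost surely on $\Omega$. Taking the union over $A$, it is ample almost surely on $\ce$.

Fix such a $\varphi$. It is bi-Lipschitz on $K$, so $\mu\circ\varphi^{-1}$ is comparable to Hausdorff measure on $\varphi(K)$. For any $\nu$ as in the theorem, the map $h\mapsto h\circ\varphi^{-1}$ from $\ch$ to $\cl^2(\nu)$ is therefore bounded and has dense range. It sends $E_\lambda$ to the unit vector $e_\lambda$. Thus $\{e_\lambda:\lambda\in\Gamma\}$ is ample in $\cl^2(\nu)$, and Theorem 2.2.1 gives (a) and (b).\qed\enddemo

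\subhead 4.3 Generic systems and examples \endsubhead
Let $d=1$. Fix $B$, $D$, $\Gamma$, and an open disc $U\subset\bc$ with real center which contains $D$. Let $\Cal I$ be the set of conformal systems whose maps extend holomorphically to $U$ and send $D$ onto disjoint subsets of its interior. In the topology of locally uniform convergence on $U$, this is an open subset of a Fr\'echet space.

\proclaim{Corollary 4.3.1} For all systems in a dense $G_\delta$ subset of $\Cal I$, conclusions \rom{(a)} and \rom{(b)} of Theorem 1.1 hold on the attractor $K$ itself.\endproclaim

\demo{Proof} It suffices to show that the systems for which $\{e_\lambda:\lambda\in\Gamma\}$ is ample in $\cl^2(\mu)$ form a dense $G_\delta$ set. Transfer $\mu$ and the $e_\lambda$ to $B^{\Bbb N}$ by the coding map. This map depends continuously on the system, in the uniform norm. The transferred measure does so in the weak-$*$ topology, because the first relation in \rom{(1.2)} determines the pair $(s,\mu)$ uniquely.

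For locally constant $f$ on $B^{\Bbb N}$ and finitely many fixed weights, the norm $\|P_f-\sum w_\lambda P_{e_\lambda}\|$ is a continuous function of a finite Gram matrix, and hence of the system. So the existence of weights which make this norm less than $1/j$ is an open condition. Ampleness is the intersection of these conditions over all $j$ and all locally constant $f$ with values in $\Bbb Q+i\Bbb Q$.

Polynomial systems are dense in $\Cal I$. Let $p_b$ be the fixed point of $\sigma_b$. Adding a small multiple of $x-p_b$ to one map varies its multiplier and leaves the other maps unchanged. So polynomial systems of type (N) are dense. With positive probability, \rom{(1.3)} is as close to the identity as we wish on any given disc. By Section 4.2, each polynomial system of type (N) therefore has arbitrarily close conjugates in $\Cal I$ with the required property.\qed\enddemo

\example{Examples 4.3.2} In these examples $d=1$, and one may take $\Gamma=\Bbb N$.
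\roster
\item"{(i)}" The system $x/3$, $(x+2)/3$ is of type (A). Its measure has no frame by \cite{DLT}, so the exceptional set in Theorem 1.1 can be nonempty. The same theorem, applied to the coefficients $|a|c_j$, and Fubini's theorem give an entire function $G$ with the following property. For almost every sufficiently small $a$, the image of the Cantor measure under $x+aG(x)$ satisfies (a) and (b).

\item"{(ii)}" The system $x/2$, $(x+2)/3$ is of type (N). So is the system $1/(1+x)$, $1/(2+x)$ on $[1/3,3/4]$, whose attractor consists of the continued fractions with digits $1$ and $2$. Indeed, its two maps have the multipliers $-((\sqrt5-1)/2)^2$ and $-(\sqrt2-1)^2$, whose moduli are multiplicatively independent.
\endroster\endexample

\remark{Remark 4.3.3} One cannot take $\epsilon=0$ in Theorem 1.1. Fix $\lambda\in\bz^d\setminus\{0\}$ and all the $\zeta_j$ except $\zeta_1$. Then $\int E_\lambda\,d\mu$, as a function of $\zeta_1$, is the Fourier transform of a nonzero compactly supported measure. It is real-analytic and not identically zero, so it is nonzero almost everywhere. Thus, almost surely, no two exponentials with integer frequencies are orthogonal in $\cl^2(\mu\circ\varphi^{-1})$.

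The proof does not exhibit a particular $\varphi$. It does not decide whether a given nonlinear attractor, such as the continued fraction set in its original coordinate, has a frame. Nor does it treat lattice systems outside (A).\endremark

\Refs
\widestnumber\key{JoPe2}
\ref\key BCMS \by M. Bownik, P. Casazza, A. W. Marcus and D. Speegle \paper Improved bounds in Weaver and Feichtinger conjectures \jour J. Reine Angew. Math. \vol 749 \yr 2019 \endref
\ref\key ClTa \by L. Cladek and T. Tao \paper Additive energy of regular measures in one and higher dimensions, and the fractal uncertainty principle \jour Ars Inven. Anal. \yr 2021 \finalinfo Paper No. 1 \endref
\ref\key DEL \by D. E. Dutkay, S. Emami and C.-K. Lai \paper Existence and exactness of exponential Riesz sequences and frames for fractal measures \paperinfo arXiv:1809.06541 \endref
\ref\key DHL \by D. E. Dutkay, J. Haussermann and C.-K. Lai \paper Hadamard triples generate self-affine spectral measures \jour Trans. Amer. Math. Soc. \vol 371 \yr 2019 \endref
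\ref\key DLT \by J. de Dios Pont, L. Liehr and M. A. Taylor \paper Cantor measures with odd base do not admit Fourier frames \paperinfo arXiv:2607.08656 \endref
\ref\key DyZa \by S. Dyatlov and J. Zahl \paper Spectral gaps, additive energy, and a fractal uncertainty principle \jour Geom. Funct. Anal. \vol 26 \yr 2016 \endref
\ref\key Eks \by F. Ekstr\"om \paper Fourier dimension of random images \paperinfo arXiv:1506.00961 \endref
\ref\key FSW \by X.-Y. Fu, Z.-J. Song and W.-J. Wang \paper A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions \paperinfo arXiv:2607.10547 \endref
\ref\key HLL \by X.-G. He, C.-K. Lai and K.-S. Lau \paper Exponential spectra in $L^2(\mu)$ \jour Appl. Comput. Harmon. Anal. \vol 34 \yr 2013 \endref
\ref\key JoPe1 \by P. E. T. Jorgensen and S. Pedersen \paper Estimates on the spectrum of fractals arising from affine iterations \paperinfo arXiv version, August 2002 \endref
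\ref\key JoPe2 \bysame \paper Dense analytic subspaces in fractal $L^2$-spaces \jour J. Anal. Math. \vol 75 \yr 1998 \endref
\ref\key Kah \by J.-P. Kahane \book Some Random Series of Functions \bookinfo 2nd ed. \publ Cambridge Univ. Press \yr 1985 \endref
\ref\key KNO \by G. Kozma, S. Nitzan and A. Olevskii \paper A set with no Riesz basis of exponentials \paperinfo arXiv:2110.02090 \endref
\ref\key Lai \by C.-K. Lai \paper On Fourier frame of absolutely continuous measures \jour J. Funct. Anal. \vol 261 \yr 2011 \endref
\ref\key Lal \by S. P. Lalley \paper Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits \jour Acta Math. \vol 163 \yr 1989 \endref
\ref\key LaWa \by C.-K. Lai and Y. Wang \paper Non-spectral fractal measures with Fourier frames \jour J. Fractal Geom. \vol 4 \yr 2017 \endref
\ref\key LiLi \by L. Li and B. Liu \paper Fourier frames on Salem measures \paperinfo preprint, 2025 \endref
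\ref\key MaUr \by R. D. Mauldin and M. Urba\'nski \paper Dimensions and measures in infinite iterated function systems \jour Proc. London Math. Soc. \vol 73 \yr 1996 \endref
\ref\key MSS \by A. W. Marcus, D. A. Spielman and N. Srivastava \paper Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem \jour Ann. of Math. \vol 182 \yr 2015 \endref
\ref\key PaPo \by W. Parry and M. Pollicott \paper Zeta functions and the periodic orbit structure of hyperbolic dynamics \jour Ast\'erisque \vol 187--188 \yr 1990 \endref
\ref\key Str1 \by R. S. Strichartz \paper Fourier asymptotics of fractal measures \jour J. Funct. Anal. \vol 89 \yr 1990 \endref
\ref\key Str2 \bysame \paper Mock Fourier series and transforms associated with certain Cantor measures \jour J. Anal. Math. \vol 81 \yr 2000 \endref
\ref\key WaTa \by Z. Wang and W. Tang \paper Entropy and frame measures for self-similar measures \paperinfo arXiv:2611.09190 \endref
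\endRefs
\enddocument
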